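# The Convergence Rate of Finite-Memory Self-Avoiding Walk in the Plane

Claude

*Autonomous unpublished manuscript*

## Abstract

The connective constant $\mu$ of the square lattice has no known closed form. A classical way to bound it is to forbid only loops of length at most $\tau$, which gives computable constants $\mu_\tau$ decreasing to $\mu$. Scaling heuristics predict an error of order $1/\tau$ in low dimensions, but the order has been established only above dimension four. We prove that $\mu_\tau-\mu=\tau^{-1+o(1)}$ on the square lattice, with no assumption on critical exponents. We first show that a critical bridge can rarely be folded at many places. We then restrict to a typical set of walks, on which a bounded number of reflections creates a loop longer than $\tau$, creates no shorter loop, and loses little information.

## 1 Introduction

Self-avoidance constrains every pair of times along a path. For this reason the number $c_n$ of $n$-step self-avoiding walks is hard to compute, and so is its growth rate $\mu$ [10]. Fisher and Sykes [4] imposed the constraint only on times at most $\tau$ apart. The resulting walks are counted by a finite matrix, whose leading eigenvalue $\mu_\tau$ decreases to $\mu$. This construction underlies rigorous numerical upper bounds on $\mu$ [12], and it raises the question of how fast the approximation converges.

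In high dimensions the lace expansion gives the answer. For sufficiently spread-out models on $\mathbb Z^d$ with $d>4$, Kawamoto [7] proved that the error has order $\tau^{-(d-2)/2}$. In the plane, one expects a stretch of a few multiples of $\tau$ steps to have a fixed positive chance of using its freedom to cross itself. This heuristic suggests an error of order $1/\tau$.

The available rigorous route uses the inequality $\mu_\tau\le c_\tau^{1/\tau}$. The Hammersley–Welsh bound [5] gives $\mu_\tau-\mu=O(\tau^{-1/2})$, with refinements in [2, 6]. Lu's recent estimate $\log(c_n/\mu^n)=o(n^{1/3})$ on the square lattice [9] gives $o(\tau^{-2/3})$. These estimates provide no lower bound on the error, and we know of no published lower bound with the predicted exponent.

The difficulty in a lower bound is to construct enough walks that intersect themselves only at long range. Cutting and rejoining a walk at scale $\tau$ usually costs a power of $\tau$, and any such loss changes the exponent. We use reflections of the tail of the walk, as in the pivot algorithm [11], and show that suitably chosen ones cost only $\tau^{o(1)}$.

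The paper makes three contributions.

- We determine the convergence exponent: $\mu_\tau-\mu=\tau^{-1+o(1)}$ as $\tau\to\infty$ through all integers.
- We show that an absolute number of reflections forces a typical self-avoiding walk of length $\tau^{1+\delta}$ to cross itself, while creating no loop of length at most $\tau$. This gives the lower bound.
- We prove a tail estimate for the number of places at which a bridge can be folded. It controls the cost of the reflections and supplies the counting estimate needed for the upper bound.

Section 2 states the result and recalls the facts used. Section 3 treats folding and the upper bound, and Section 4 treats the lower bound. Section 5 discusses what remains open. The appendices contain the deferred proofs.

## 2 Finite-memory walks and the convergence problem

### 2.1 The model

A *walk* $\omega=(\omega_0,\dots,\omega_n)$ is a nearest-neighbour path in $\mathbb Z^2$, considered up to translation. Write $|\omega|=n$ and $\omega_i=(x_i,y_i)$, and let $\omega[i,j]$ denote a subwalk. A walk has *memory $\tau$* if $\omega_i\ne\omega_j$ whenever $0<j-i\le\tau$. Let $c_{n,\tau}$ count such walks of length $n$. By submultiplicativity, the limits
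$$
\mu=\lim_{n\to\infty}c_n^{1/n},\qquad \mu_\tau=\lim_{n\to\infty}c_{n,\tau}^{1/n}
$$
exist.

**Theorem 2.1 (Convergence rate).** *For every $\varepsilon>0$ and all sufficiently large $\tau$,*
$$
\tau^{-1-\varepsilon}\le\mu_\tau-\mu\le\tau^{-1+\varepsilon}.
$$

### 2.2 Bridges and unfolding

The *weight* of a walk is $\operatorname{wt}(\omega)=\mu^{-|\omega|}$, and the weight of a set is the sum over its members. The *reflections at time $t$* are the map $R_t$, which reverses all horizontal steps after time $t$, and its analogue for vertical steps.

A self-avoiding walk is a *half-plane walk* if $x_i>x_0$ for all $i\ge1$. It is a *bridge* if also $x_i\le x_n$ for all $i$, and its *span* is then $x_n-x_0$. A time $0<t<n$ is a *renewal time* of a bridge if $\omega[0,t]$ and $\omega[t,n]$ are both bridges. A nonempty bridge without renewal times is a *block*. Every bridge factors uniquely into blocks.

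We use four classical facts; see [10, Chapters 1, 3 and 4].

1. We have $c_n\ge\mu^n$. The bridges of any given length have total weight at most $1$.
2. The blocks have total weight exactly $1$ [8]. Thus weight is a product probability measure on bridges with a given number of blocks.
3. Cut a half-plane walk at the last maximum of $x$, then at the last minimum of the remainder, and so on. After alternate pieces are mirrored, the *pieces* are bridges with strictly decreasing spans, and they determine the walk [5]. Let $N(\omega)$ be their number.
4. Self-avoiding walks of length $n$ inject into pairs of half-plane walks of total length $n+1$.

Throughout, $C$ denotes an absolute constant whose value may change.

## 3 Folding a bridge

### 3.1 The number of fold times

A renewal time $t$ of a bridge $\omega$ is a *fold time* if $R_t\omega$ is self-avoiding. The step arriving at a fold time must be vertical, so each fold time is *upward* or *downward*. If $P,P'$ are consecutive pieces of a half-plane walk, their junction is a fold time of $PP'$.

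Planarity allows two folds of the same orientation to be combined.

**Lemma 3.1 (Double fold).** *Let $r<s<u<q$ be renewal times of a bridge $\omega$ of length $n$, with $s$ and $u$ upward fold times. Suppose that*
$$
x_u-x_s<\min\{x_s-x_r,\ x_q-x_u\},\qquad x_q-x_r\le\min\{x_r-x_0,\ x_n-x_q\}.
$$
*Then $(R_sR_u\omega)[r,q]$ is a bridge.*

The result contains a zigzag in the sense of Duminil-Copin and Hammond [3]. A bridge with many fold times therefore produces many other bridges, which limits its weight.

**Proposition 3.2 (Few fold times).** *For every $\varepsilon>0$ there is $\kappa>0$ such that, for large $n$, the bridges of length at most $n$ with more than $n^\varepsilon$ fold times have total weight at most $\exp(-n^\kappa)$.*

These two statements are proved in Appendices A.1 and A.2.

### 3.2 The upper bound

**Proposition 3.3 (Counting estimate).** *For every $\varepsilon>0$ and all large $n$,*
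$$
\sum_{\substack{\omega\text{ half-plane}\\|\omega|\le n}}\operatorname{wt}(\omega)e^{N(\omega)}\le\exp(n^\varepsilon),
\qquad
\sum_{m\le n}c_m\mu^{-m}\le\exp(n^\varepsilon).
$$

The proof, in Appendix A.3, follows the scheme of Lu [9]. That scheme tests neighbouring pieces near each junction and gains a factorial from the ordering of their spans. We use Proposition 3.2 in place of Lu's junction estimate.

Every $\tau$-step subwalk of a memory-$\tau$ walk is self-avoiding, so $c_{m\tau,\tau}\le c_\tau^m$. Hence
$$
\mu_\tau\le c_\tau^{1/\tau}\le\mu\exp(\tau^{\varepsilon-1}).
$$
Since $\varepsilon$ is arbitrary, this proves the upper bound in Theorem 2.1.

## 4 Creating long loops

Fix $\delta\in(0,1)$, take $\tau$ large, and set
$$
n=\tau\lceil\tau^\delta\rceil,\qquad k=\lceil\tau^{\delta/6}\rceil^2 .
$$

### 4.1 A typical set

A self-avoiding walk is *oscillating* if there are times $0=t_0<t_1<\dots<t_k=|\omega|$ with the following property: for every $j\ge1$, both the maximum and the minimum of $x$ over $[0,t_j]$ are attained in $(t_{j-1},t_j]$.

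A walk is *bad* if one of its subwalks, after a lattice symmetry and possibly time reversal, is oscillating or is a bridge with more than $k$ fold times. A self-avoiding walk of length $n$ is *typical* if no walk obtained from it by at most $4000$ reflections is bad.

**Lemma 4.1.** *For some $\kappa=\kappa(\delta)>0$ and all large $\tau$, the self-avoiding walks of length $n$ that are not typical have total weight at most $\exp(-n^\kappa)$.*

The proof is in Appendix B.1.

### 4.2 Three moves

We give the definitions for the direction $+x$. They apply equally in the other three lattice directions. Records, cuts and reflection times are required to lie in $[\tau,n-\tau]$.

A time $t$ is a *record* if $x_i\le x_t$ for $t-\tau\le i\le t$. A record is a *cut* if also $x_j>x_t$ for $t<j\le t+\tau$. The intervals $(i\tau,(i+1)\tau]$ are called *cells*.

The *anchors* are the multiples of $\tau$ together with the first record of each direction in each cell. There are at most $6n/\tau$ anchors. Whether $a$ is an anchor depends only on $\omega[0,a]$.

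The following *moves* may be applied to a self-avoiding walk of length $n$.

**(a) Unfold.** If $s$ is a record and $x_j<x_s$ for $s<j\le s+\tau$, apply $R_s$.

**(b) Straighten.** Suppose that $s$ is a record, $u>s$, and
$$
x_u\le x_j<x_s\quad(s<j\le u),\qquad x_j>x_u\quad(u<j\le u+\tau). \tag{1}
$$
Suppose also that some anchor $a\le s$ satisfies
$$
|x_a-x_s|\le480\,(x_s-x_u). \tag{2}
$$
Apply $R_sR_u$.

**(c) Flip.** If $t$ is the first cut of its direction in its cell, reverse all vertical steps after $t$.

We also allow these moves to be applied to the time-reversed walk. We then compose with a global reflection, so that the first $\tau$ steps of the walk remain unchanged. Thus every move consists of one or two reflections.

**Lemma 4.2 (Cost of a move).** *The result of a move has memory $\tau$. For large $\tau$, a walk that is not bad results from a move on at most $\tau^{4\delta}$ self-avoiding walks.*

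**Proposition 4.3 (Forcing a loop).** *For large $\tau$, every typical walk can be turned into a walk that is not self-avoiding by at most $2000$ moves.*

The proofs are in Appendices B.2 and B.3. The second rests on winding. A self-avoiding walk running from its unique leftmost vertex to its unique rightmost vertex has total turning zero. We arrange for such a subwalk to contain a cut pointing left. A flip at that cut makes the total turning nonzero.

### 4.3 The lower bound

For each typical $\omega$, fix a sequence of moves as in Proposition 4.3 and call its result $\phi(\omega)$. This walk has memory $\tau$ and is not self-avoiding. Its first $\tau$ steps agree with those of $\omega$. Its last $\tau$ steps are those of $\omega$ transformed by a lattice symmetry $g(\omega)$. No walk in the sequence is bad, so Lemma 4.2 shows that $\phi$ is at most $D$-to-one, where
$$
D=\tau^{8001\delta}.
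$$

Divide a self-avoiding walk of length $mn$ into $m$ segments of length $n$. By Lemma 4.1 and Proposition 3.3, the walks with more than $m/2$ atypical segments have weight at most
$$
2^m\exp\!\big(-mn^\kappa/2+mn^{\kappa/2}\big)\le\tfrac12 .
$$
Since $c_{mn}\ge\mu^{mn}$, at least $\mu^{mn}/2$ walks have at least $m/2$ typical segments.

Take one of these walks and any set $S$ of its typical segments. Replace each segment $\omega\in S$ by $\phi(\omega)$, and carry the later segments along by $g(\omega)$. The $2\tau$ steps around each segment boundary are congruent to the original ones, so the output has memory $\tau$.

The output determines $S$, because $S$ consists exactly of the segments that are not self-avoiding. Decoding from left to right shows that the output has at most $D^{|S|}$ preimages. Therefore
$$
c_{mn,\tau}\ \ge\ \sum_{\text{walks}}\ \sum_S D^{-|S|}\ \ge\ \tfrac12\,\mu^{mn}(1+1/D)^{m/2}.
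$$
Letting $m\to\infty$ gives
$$
\mu_\tau-\mu\ \ge\ \frac{\mu\log(1+1/D)}{2n}\ \ge\ \tau^{-1-8003\delta}
$$
for large $\tau$. Since $\delta$ is arbitrary, this completes the proof of Theorem 2.1. ∎

## 5 Discussion

Theorem 2.1 identifies the exponent governing finite-memory approximation on the square lattice. In particular, memory $\eta^{-1+o(1)}$ is necessary and sufficient for $\mu_\tau$ to lie within $\eta$ of $\mu$.

We have not shown that $\tau(\mu_\tau-\mu)$ stays between two positive constants, and the subpolynomial losses in our estimates prevent this. The argument also does not cover dimensions three and four, since both Lemma 3.1 and the winding argument use planarity.

## Appendix A: Proofs for Section 3

### A.1 Proof of Lemma 3.1

Translate so that $x_s=0$, and put $b=x_u-x_s$. The walk $(R_sR_u\omega)[r,q]$ has three parts:

- $\alpha=\omega[r,s]$, which ends at $v=\omega_s$;
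- $\beta$, which runs from $v$ to a vertex $v'$ in column $-b$;
- $\gamma$, which starts at $v'$ and then stays in $\{x>-b\}$.

The first hypothesis gives the inequalities required of a bridge. Since $s$ and $u$ are fold times, $\alpha\cap\beta=\{v\}$ and $\beta\cap\gamma=\{v'\}$. It remains to show that $\alpha$ and $\gamma$ are disjoint.

Extend $(R_s\omega)[s,n]$ by a horizontal ray to the right from $v$ and a horizontal ray to the left from its last vertex. This gives a simple curve $\Gamma_1$ that separates the plane into an upper and a lower side. The set $\alpha\setminus\{v\}$ avoids $\Gamma_1$, because $s$ is a fold time and $x_s-x_r\le x_n-x_s$. This set is connected and contains $v-(0,1)$, so it lies below $\Gamma_1$.

Next, mirror $\omega[0,u]$ in column $0$. Extend it by a ray to the right from its first vertex and a ray to the left from $v'$, obtaining a simple curve $\Gamma_2$. The set $\gamma\setminus\{v'\}$ avoids $\Gamma_2$, because $u$ is a fold time and $x_q-x_u\le x_u-x_0$. The curve $\Gamma_2$ enters $v'$ from below and leaves to the left, while $\gamma$ leaves to the right. Hence $\gamma\setminus\{v'\}$ lies above $\Gamma_2$.

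In the strip $-b<x<0$, both curves coincide with $\beta$. They have the same upper and lower sides there, as one sees by counting crossings of a ray that runs upward within the strip. So $\alpha$ and $\gamma$ do not meet in this strip. The only other column they could share is column $0$. The vertices of $\alpha$ in that column are fixed by the mirror, so they lie on $\Gamma_2$ and are avoided by $\gamma$. ∎

### A.2 Proof of Proposition 3.2

We may assume $\varepsilon<1$. Set
$$
J=\lceil2/\varepsilon\rceil+1,\quad \kappa=\frac{\varepsilon}{4J},\quad m=\lceil n^\kappa\rceil,\quad B=2\lceil\log_2n\rceil+3,\quad K=3Bm.
$$
At the cost of a factor $2$ in weight, consider only bridges with more than $n^\varepsilon/2$ upward fold times.

**Finding a regular run.** Partition the columns strictly between the two endpoints into at most $C\log n$ intervals, each of diameter at most its distance from either endpoint. Dyadic intervals measured from the nearer endpoint have this property. One interval contains the columns of at least $n^\varepsilon/(C\log n)$ upward fold times. We use only these fold times, so the second hypothesis of Lemma 3.1 always holds.

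Call the time interval between two consecutive such fold times a *gap*. For large $n$, there is a run of $K^J\lceil n^{\varepsilon/2}\rceil$ consecutive gaps. Divide it into $K$ parts with equally many gaps. If some part lasts less than $n^{-\varepsilon/2}$ times the duration of the run, replace the run by that part and repeat.

Durations lie between $1$ and $n$, so there are fewer than $2/\varepsilon$ replacements. We end with a run of some duration $T$ divided into $K$ parts. Each part has at least $n^{\varepsilon/2}$ gaps and duration at least $Tn^{-\varepsilon/2}$.

**Producing many bridges.** Group the parts into consecutive triples, and the triples into $m$ batches of $B$ triples each. Within a batch, at most $\log_2n+1$ triples have span at least the total span of the preceding triples, since each such triple at least doubles that total. The same holds with the order reversed. Each batch therefore contains a triple whose span is smaller than the total span on either side of it within the batch. Fix one such triple in each batch.

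In each fixed triple, choose $s$ as the start of a gap in the first part and $u$ as the end of a gap in the third part. There are at least $n^{\varepsilon m}$ choices in all. Apply $R_sR_u$ in every batch. By Lemma 3.1, with $r$ and $q$ the ends of the batch, each batch remains a bridge. The output is thus a bridge of the original length.

**Decoding.** Given any time $i$ in the middle part of a fixed triple, we can recover $s$ and $u$ from the output. Indeed, $s$ is the last maximizer of $x$ up to time $i$, and $u$ is the last minimizer of $x$ from time $i$ onward.

If the run starts at $r_0$, every part contains a time $\lfloor r_0+jTn^{-\varepsilon/2}\rfloor$ with $j$ an integer in $[0,n^{\varepsilon/2}]$. So the input and the choices are determined by the output, the two ends of the run, and $m$ such integers.

The outputs have total weight at most $n+1$. The weight to be bounded is therefore at most
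$$
2(n+1)^3\,(2n^{\varepsilon/2})^m\,n^{-\varepsilon m}\le e^{-m}
$$
for large $n$. ∎

### A.3 Proof of Proposition 3.3

**The junction estimate.** Call a pair of bridges $(\alpha,\beta)$ *compatible* if $|\alpha|+|\beta|\le n$ and either one of them is empty or their junction is a fold time of $\alpha\beta$. Let $p(a,b)$ be the probability that independent strings of $a$ and $b$ blocks are compatible. Deleting outer blocks preserves compatibility, so $p$ is nonincreasing in each variable. For $j\ge1$, Proposition 3.2 gives
$$
j\,p(j,j)\le\sum_{a=1}^{j}p(a,j+1-a)\le n^\varepsilon+ne^{-n^\kappa}\le2n^\varepsilon .
$$
Here the sum is the expected number of fold times of a string of $j+1$ blocks, on the event that its length is at most $n$. Consequently,
$$
p(g-1,h-1)\le\frac{4n^\varepsilon}{\min\{g,h\}}\qquad(g,h\ge1). \tag{3}
$$

**One range of spans.** Put $L=\lceil\log_2n\rceil+1$, and fix a power of two $A\le n$. The pieces with spans in $[A,2A)$ are consecutive. Let $Z_A$ be the sum of $\prod_i e\operatorname{wt}(P_i)$ over all sequences of bridges of length at most $n$ that have strictly decreasing spans in $[A,2A)$ and compatible neighbours. The empty sequence is included. The first sum in the proposition is at most $\prod_AZ_A$, a product of at most $L$ factors.

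Let $S_j$ be the span of $j$ independent blocks, and set
$$
U=\mathbb E\min\{j:S_j\ge2A\}\in[1,2A],\qquad M=3L\lceil2U\rceil .
$$
Markov's inequality gives $\mathbb P(S_{\lceil2U\rceil}<2A)\le1/2$. By independence,
$$
\mathbb P(S_m<2A)\le n^{-3}\qquad(m\ge M). \tag{4}
$$
Now draw blocks in groups of $h$. The total span reaches $2A$ once $4L$ groups have each had span at least $A/(2L)$. Thus $U\le4Lh/\mathbb P(S_h\ge A/(2L))$, which gives
$$
\mathbb P\big(S_h\ge A/(2L)\big)\le CL^2h/M. \tag{5}
$$

**Labels.** We label each piece by its number of blocks $m$, a choice of one of its ends, and two powers of two $h,h'\le M$. Its first $h-1$ and last $h'-1$ blocks are called *tested*. The label will force an event depending only on the untested blocks, of probability at most
$$
\frac{CL^2hh'}{Mm}. \tag{6}
$$

If $m>M$, take $h=h'=1$ and use (4).

If $m\le M$, cover the first $\lceil m/2\rceil$ blocks by the index ranges $[h,2h)$, with $h=1,2,4,\dots$, truncated at $\lceil m/2\rceil$. Cover the last $\lceil m/2\rceil$ blocks symmetrically. One of these at most $2L$ ranges has span at least $A/(2L)$. Suppose it is the range $[h,2h)$ counted from the start; the other case is symmetric. Let $h'$ be the largest power of two not exceeding $\lfloor m/2\rfloor+1$. This range and the two tested strings are pairwise disjoint, and $h'\ge m/4$. So (5) gives (6).

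For each $m$ there are at most $2L$ labels. The sum of $1/m$ over all labels is therefore at most $CL^2$.

**Summing over pieces.** For a piece $P$, let $\alpha_g$ be a string of $g-1$ independent blocks and define
$$
F(P)=\max_g\ g\,\mathbb P\big((\alpha_g,P)\text{ is compatible}\big),
$$
where $g$ ranges over the powers of two up to $M$. Define $F'(P)$ in the same way using $(P,\alpha_g)$. Both are at least $1$. Put
$$
V(P)=\operatorname{wt}(P)F(P)F'(P)/M .
$$

To bound $\sum_PV(P)$, replace each maximum by a sum and split according to the label of $P$. Retain only the two compatibility conditions on tested blocks and the event forced by the label. These are independent. By (3), $g\,p(g-1,h-1)\le4n^\varepsilon M/h$. Hence
$$
\sum_PV(P)\le\frac1M\sum_{\text{labels}}\frac{CLn^\varepsilon M}{h}\cdot\frac{CLn^\varepsilon M}{h'}\cdot\frac{CL^2hh'}{Mm}\le CL^6n^{2\varepsilon}. \tag{7}
$$

In a sequence contributing to $Z_A$, fix the pieces in even positions. The possible pieces between two of them, $P$ and $P'$, have total weight at most
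$$
\sum_{\text{labels}}\frac{F'(P)}h\cdot\frac{F(P')}{h'}\cdot\frac{CL^2hh'}{Mm}\le\frac{CL^4F'(P)F(P')}{M}.
$$
If a neighbour is missing, the same bound holds with its factor replaced by $M$.

With $r$ even pieces, summing over the odd pieces thus leaves at most $M(CL^4)^{r+1}\prod V(P)$, where the product is over the even pieces. These are distinct and ordered by span, so
$$
Z_A\le CML^4\sum_{r\ge0}\frac{\big(CL^4\sum_PV(P)\big)^r}{r!}\le CML^4\exp(CL^{10}n^{2\varepsilon}).
$$
Multiplying over $A$ and decreasing $\varepsilon$ proves the first inequality. The second follows from fact 4 in Section 2.2. ∎

## Appendix B: Proofs for Section 4

### B.1 Proof of Lemma 4.1

Write $k=h^2$. We first bound the weight of oscillating walks of length at most $n$. Consider the running maximum and minimum of $x$ at the times $t_0,t_h,t_{2h},\dots,t_k$.

Suppose that one of them is unchanged between two consecutive such times. Then some prefix has at least $h$ vertices in an extreme column. Each of these vertices, except possibly the two endpoints, lies on a vertical edge of the prefix. So that column contains at least $(h-2)/3$ vertex-disjoint edges of the prefix.

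Replace any nonempty set of these edges by the other three sides of the unit squares just outside the column. The result is self-avoiding, has length at most $3n$, and determines the prefix and the chosen set. By Proposition 3.3, such prefixes have weight at most $\exp(-ch+n^{o(1)})$, where $c>0$ is absolute.

Otherwise, each of the $h$ intervals $(t_{ih},t_{(i+1)h}]$ contains both a new strict maximum and a new strict minimum. List the times of new strict extrema and group them into maximal runs of one type. There are at least $h+1$ runs. Read the walk backward from the last listed time. Up to a mirror, this is a half-plane walk whose decomposition cuts at the final time of each earlier run. It has at least $h$ pieces. By Proposition 3.3, such prefixes have weight at most $\exp(-h+n^{o(1)})$.

In both cases the rest of the walk contributes a factor $\exp(n^{o(1)})$. Since $h$ is at least a fixed positive power of $n$, we may combine this with Proposition 3.2. The subwalks that make a walk bad then have total weight at most $\exp(-n^{\kappa'})$ for some $\kappa'>0$.

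A bad walk obtained from a self-avoiding walk by at most $4000$ reflections is a concatenation of one such subwalk and at most $4002$ self-avoiding walks. It arises from at most $(Cn)^{4000}$ original walks. A final application of Proposition 3.3 proves the lemma for any $\kappa<\kappa'$. ∎

### B.2 Proof of Lemma 4.2

By symmetry, it suffices to consider forward moves in the direction $+x$, at the cost of a constant factor in the count. Let $\omega'$ be the result, with horizontal coordinate $x'$.

Every reflection time of the move is a cut of $\omega'$. Let $0<j-i\le\tau$. If a reflection time lies in $[i,j)$, then $x'_i<x'_j$. Otherwise $\omega'[i,j]$ is congruent to a subwalk of the original walk. In either case $\omega'_i\ne\omega'_j$.

Now suppose that $\omega'$ is not bad. We count its preimages under each move.

**Flips.** A flip does not change $x$, so its cell determines its time. There are at most $n/\tau$ preimages.

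**Unfoldings.** Let $s_1<\dots<s_m$ be the possible reflection times in one cell. They are all cuts, so $\omega'[s_1,s_m]$ is a bridge with renewal times $s_2,\dots,s_{m-1}$. Folding this bridge at $s_i$ gives a subwalk of the corresponding self-avoiding preimage. Thus these renewal times are fold times, and $m\le k+2$.

**Straightenings.** The anchor $a$ in (2) is also an anchor of $\omega'$, since the two walks agree up to time $s$. Fix $a$, the cell of $s$, and the power of two $d$ with $d\le x_s-x_u<2d$. By (2), $x'_s$ lies in one of at most $C$ intervals of $d$ consecutive columns. Fix this interval too.

Let $s_1<\dots<s_m$ be the possible values of $s$. Any partner $u$ of $s_i$ satisfies $u>s_m$. Otherwise, since $s_m$ is a record of $\omega'$, we would have
$$
x'_{s_m}\ge x'_u\ge x'_{s_i}+d,
$$
contrary to the choice of interval. The argument for unfoldings therefore applies and gives $m\le k+2$. Given $s$, the same argument leaves at most $k+2$ values of $u$ in each cell.

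Altogether there are at most $C(n/\tau)^3k^2\log n\le\tau^{4\delta}$ preimages. ∎

### B.3 Proof of Proposition 4.3

Suppose that the conclusion fails for some typical walk. Then every walk reached from it in at most $2000$ moves is self-avoiding and not bad. Coordinates below refer to the current walk. The *width* of a time interval is the maximum of $x$ on it minus the minimum.

**Finding records.** For any $c$ away from the ends of the walk, the interval $[c-k\tau,c]$ contains a record in direction $+x$ or $-x$. To see this, note that the walk read backward from $c$ is not oscillating. So for some $j\le k$, the maximum or the minimum over $[c-j\tau,c]$ is attained only in $[c-(j-1)\tau,c]$. A time attaining it is a record.

**Advancing a record.** Let $r$ be a record in direction $+x$, let $\ell\ge\tau$, and put $t_j=r+j\ell$. The walk from $r$ is not oscillating. So for some $1\le j\le k$, one of the following holds.

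- *The maximum over $[r,t_j]$ is not attained in $(t_{j-1},t_j]$.* Its last time of attainment $s$ is a record, and move (a) applies at $s$.
- *The minimum over $[r,t_j]$ is not attained in $(t_{j-1},t_j]$.* Let $u$ be its last time of attainment, and let $s$ be the last maximizer on $[r,u]$. Then $s$ is a record and
$$
x_u\le x_r\le x_s. \tag{8}
$$
If $s=u$, this time is already a cut. Otherwise (1) holds, so move (b) applies whenever (2) does.

After the indicated move, if any, there is a cut in $[r,t_j]$. The subwalk on $[t_{j-1},t_j]$ keeps its width and lies in $\{x\ge x_r\}$. Hence the last maximizer on $[r,t_j]$ is a record whose $x$-coordinate exceeds $x_r$ by at least that width. It comes after the reflection times of the move.

If $r$ is an anchor, (8) implies (2). Take $\ell=\tau$, and let $r$ be the first record of its direction in the cell of a record found above. We conclude that at most one move creates a horizontal cut in
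$$
[c-(k+2)\tau,\ c+k\tau]
$$
that is the first of its direction in its cell. The reflection times also lie in this interval. The same holds for vertical cuts.

**Choosing a narrow interval.** Put $\Lambda=20k\tau$, and let $w_i$ be the width of $[i\Lambda,(i+1)\Lambda]$. We have $w_i\ge1$, since a long vertical segment is oscillating.

Start with an index at the middle of the walk. Whenever an index within distance $2000k$ has less than half the current width, move to it. There are at most $\log_2n$ such steps. Since $k\Lambda\log n=o(n)$, we remain far from the ends of the walk. We obtain an interval $I=[a,b]$ of this grid, of width $w$, such that the $2000k$ intervals on either side all have width at least $w/2$.

Using $c=a+4k\tau$, $a+10k\tau$ and $a+16k\tau$, create a vertical cut $v_1$, a horizontal cut $t$ and a vertical cut $v_2$, in that order. This takes at most three moves. At most two of the reflections change horizontal steps, so $I$ now has width at most $3w$.

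Being the first cut of a given direction in a cell depends only on the walk within $2\tau$ steps. All other reflections, above and below, occur farther than this from the cut in question. Flips at $v_1$, $t$ and $v_2$ therefore remain available.

**Pushing an arm outward.** Put $H=40w$. The *forward arm* is the walk after $b$, with coordinate $\xi_i=x_i-x_b$. We claim that at most $960$ moves produce a time $T>b$ with $|\xi_T|\ge3H$.

Find a horizontal record in $[b,b+k\tau]$, say in direction $+x$. Advance it repeatedly with $\ell=2\Lambda$, stopping as soon as the part of the arm inspected contains such a time $T$. In each round, $[t_{j-1},t_j]$ comes after all earlier reflection times and contains an interval of the grid. Its width is therefore at least $w/2$.

If a round calls for move (b) and $x_s-x_u\ge w/4$, then (2) holds with anchor $b$, because $|\xi_s|<3H=120w$. If instead $x_s-x_u<w/4$, omit the move. By (8), the maximum over $[r,t_j]$ is still at least $x_r+w/4$.

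Every round thus advances the record by at least $w/4$. At most $6H/(w/4)=960$ rounds are needed. Each uses at most $2k\Lambda$ steps, so we stay among the intervals of width at least $w/2$.

**Giving each arm a lead.** Say that the forward arm has a *lead* at time $i\ge b$ if
$$
\Big|\max_{[b,i]}\xi+\min_{[b,i]}\xi\Big|\ge H .
$$
We show that at most one more move produces a lead. Suppose that there is none up to time $T+k\tau$.

Take $t_0=b$ and $t_j=T+(j-1)\tau$ for $1\le j\le k$. Since there is no lead, the maximum of $\xi$ on $[b,T]$ exceeds $2H$ and its minimum is below $-2H$. Both are attained in $(t_0,t_1]$. The arm is not oscillating, so for some $j\ge2$ one extreme over $[b,t_j]$ is not attained in $(t_{j-1},t_j]$. By symmetry, assume it is the minimum.

Let $u$ be its last time of attainment, and let $s$ be the last maximizer on $[b,u]$. Then $\xi_u<-2H$, and the absence of a lead at $u$ gives $\xi_s>H$. As $I$ has width at most $3w$, the time $s$ is a record. Condition (1) holds, and so does (2) with anchor $b$.

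After move (b), the maximum on $[b,u]$ is $2\xi_s-\xi_u$ and the minimum is at least $\xi_u$, in terms of the old coordinates. Their sum exceeds $H$, so there is a lead.

Apply the same procedure in reversed time to the *backward arm*, which is the walk before $a$ with coordinate $x_i-x_a$. Up to a global reflection, this changes neither $I$ nor the forward arm.

**Separating the endpoints.** At its first lead, an arm is at a new strict extreme, at some distance $B\ge H$ from its root. Its extent on the opposite side is exactly $B-H$. Choose the arm with the smaller value of $B$ and stop it at its first lead. Stop the other arm when it first reaches horizontal distance $B-H/2$ from its own root. Let $\sigma$ be the subwalk consisting of the two stopped arms and $I$.

A flip at $v_1$ reverses the horizontal direction of both the step leaving $t$ and the forward arm. A flip at $v_2$ reverses that of the forward arm but leaves the step at $t$ unchanged. With at most two flips, we can therefore arrange that:

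- the two arms end on opposite sides of their respective roots;
- the step leaving $t$ points toward the side on which the backward arm ends.

The width of $I$ is now at most $9w$.

For the following check, put the root of the second arm in column $0$ and let that arm end on the left. It ends in column $-B+20w$, and its other vertices lie strictly between columns $-B+20w$ and $B-20w$. The subwalk on $I$ lies in columns $[-9w,9w]$. The first arm has its root in some column $z$ with $|z|\le9w$. It lies in columns $[z-B+40w,\ z+B]$ and reaches column $z+B$ only at its end.

Since $B\ge40w$, the two endpoints of $\sigma$ are its unique leftmost and unique rightmost vertices. The step leaving $t$ points opposite to the first and last steps of $\sigma$.

**The winding contradiction.** If the endpoints of a self-avoiding walk are its unique leftmost and unique rightmost vertices, then its signed turning angles sum to zero. To see this, close the walk by a rectangular detour above it. The detour contributes turning $\pm2\pi$, which is the entire turning of the resulting simple polygon. Fixed boundary winding plays a related role in [1].

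Let $\theta$ be the turning of $\sigma$ from its first step to the step leaving $t$. These steps point in opposite directions, so $\theta$ is an odd multiple of $\pi$. The remaining turning is $-\theta$.

Now flip at $t$. All horizontal coordinates are unchanged, and the remaining turning becomes $+\theta$. The new subwalk has total turning $2\theta\ne0$, so it is not self-avoiding. We have used at most $3+2\cdot961+2+1<2000$ moves, which is the required contradiction. ∎
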